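\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{\z@}{2ex}{-0.5em}{\normalsize\bfseries}}
\makeatother
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem*{lem*}{Lemma}
\newtheorem*{cor*}{Corollary}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem*{cl}{Claim}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\CH}{\mathrm{CH}}
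\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Spec}{\mathrm{Spec}}

\begin{document}
\title{On the Trace Conjecture for quasi-smooth correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
 Let $A$ be a derived Artin stack over a finite field, and let $C$ be a self-correspondence of $A$ whose right leg is quasi-smooth.
 The stack of shtukas of $C$ carries two cycle classes: its virtual fundamental class, and a Frobenius-twisted Lefschetz--Verdier trace.
 The Trace Conjecture of Feng, Yun and Zhang predicts that they agree when $A$ is a derived Hitchin stack.
 The equality was known for smooth $A$ and for Hitchin stacks of low corank.
 We prove it for every $A$ which is locally almost of finite presentation.
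\end{abstract}

\section*{Introduction}
Let $A$ be a derived Artin stack locally almost of finite presentation over $\Fq$, and let $\Fr\colon A\to A$ be its Frobenius endomorphism.
Let
\[
 A\xleftarrow{\ c_0\ }C\xrightarrow{\ c_1\ }A
\]
be a correspondence such that $c_1$ is quasi-smooth of relative dimension $d$.
The \emph{stack of shtukas} $\Sht(C)$ is the derived fiber product of $(\Fr\circ c_0,c_1)\colon C\to A\times A$ and the diagonal.
Its Chow group $\CH_d(\Sht(C))$, taken with rational coefficients, contains two distinguished elements:
\begin{itemize}
 \item The differential of $\Fr$ vanishes, so $\Sht(C)$ is quasi-smooth of dimension $d$, however singular $A$ may be.
       Hence it has a virtual fundamental class $[\Sht(C)]$.
 \item The relative fundamental class of $c_1$ is a cohomological correspondence
       $\mathfrak{c}_A\colon c_0^*\Q\to c_1^!\Q(-d)[-2d]$ of motivic sheaves.
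       Its twist by Frobenius has a Lefschetz--Verdier trace $\Tr^{\Sht}(\mathfrak{c}_A)$.
\end{itemize}
In the main example, $A$ is a derived Hitchin stack and $C$ is its Hecke stack with $r$ legs.
Then $\Sht(C)$ is made up of the derived special cycles of \cite{FYZ}, whose virtual classes are the Fourier coefficients of higher theta series.
An expression of these classes as traces allows one to study them by operations on sheaves, such as the Fourier transform.

\begin{conj*}[Trace Conjecture]
 We have $\Tr^{\Sht}(\mathfrak{c}_A)=[\Sht(C)]$ in $\CH_d(\Sht(C))$.
\end{conj*}

\noindent
For Hitchin stacks this is the conjecture of Feng, Yun and Zhang (see \cite{FYZ3}), and the general setting above is that of Feng and Khan \cite[\S6.4]{FK}.
Our result is the following.

\begin{thm*}
 The Trace Conjecture holds for all $A$ and $C$ as above.
 In particular, it holds for derived Hitchin stacks of every rank and corank, with any number of legs.
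\end{thm*}

The case where $A$ is smooth is treated in \cite[\S4]{FYZ1} for $\ell$-adic Borel--Moore homology, and in \cite[\S6.4]{FK} for Chow groups.
There both classes are the Gysin pullback of $[C]$ along the diagonal, an operation which does not exist for singular $A$.
When $A$ is singular but $c_1$ is \'etale, the question is one about true and naive local terms.
See \cite{Fu}, \cite{Va}, \cite{J} for schemes, and \cite{GV} for the Frobenius of an Artin stack.
Further identities between special cycles and traces are obtained in \cite{FK} and \cite{W}.
Recently, Feng, Yun and Zhang \cite{FYZ3} proved the conjecture for Hitchin stacks of low corank, using dimension bounds on special cycles,
and made it a key input of their proof of the Modularity Conjecture.
In general $\Sht(C)$ has components of dimension larger than $d$, so the equality cannot be tested at generic points.
Our argument needs no dimension bound, no quasi-compactness, and no global embedding into a smooth stack.

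We now describe the method.
Every stack $X$ has a \emph{normal deformation} $D_X\to\A^1$, whose fiber over $t\neq0$ is a point,
and whose fiber over $t=0$ is the intrinsic normal bundle $N_X$ of $X$ (see \cite{Kh}, \cite{HKR}).
This construction commutes with fiber products, and we apply it to the whole diagram which defines $Z:=\Sht(C)$.
Over $t\neq0$ we obtain the identity correspondence of a point, whose trace is $1$.
The specialization of $1$ to $t=0$ is the pullback of $[Z]$ to the vector bundle stack $N_Z$;
this is essentially the definition of the virtual class in \cite{BF} and \cite{Kh}.
It remains to see that the same specialization is the pullback of $\Tr^{\Sht}(\mathfrak{c}_A)$.

Traces commute with specialization in locally acyclic families \cite{LZ}, but $D_A\to\A^1$ is in general not locally acyclic.
We show in \S\ref{sec2} that it is so \emph{along the zero section} $A\to N_A$, also after base change (Theorem \ref{acyc}).
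This turns out to be enough.
Indeed, since its differential vanishes, Frobenius maps all of $N_A$ into the zero section.
The resulting computation is carried out in \S\ref{sec3}.
It uses no other property of Frobenius, and we prove the formula for any correspondence whose left leg has zero differential (Theorem \ref{general}).

The evaluation of a local term by means of a one-parameter family is a known technique; see \cite{Va}, \cite{LZ}, \cite{Ab}.
The closest precedent is the work of Varshavsky \cite{Va}, extended in \cite{J}, \cite{FK}, \cite{GV}.
He deforms to the normal cone of an invariant closed subscheme, and observes that a contracting map degenerates to a map into the zero section.
We use the same observation, with the morphism $A\to\Spec(\Fq)$ in place of the inclusion of an invariant subscheme.

\subsection*{Conventions}
\begin{itemize}
 \item We work over a perfect field $k$.
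       Artin stacks are allowed to be higher Artin stacks.
       A \emph{stack} is a derived Artin stack over $k$ whose classical truncation is locally of finite type.
       We write \emph{lafp} for ``locally almost of finite presentation over $k$''.
       This means that, in addition, all the sheaves $\pi_n\mathcal{O}$ are coherent.
 \item Fiber products are derived, and $a_X\colon X\to\Spec(k)$ denotes the structural morphism.
 \item We put $S:=\Spec(k[t])$ and $\eta:=S\setminus\{0\}$.
       For any stack $X$ over $S$, the inclusions of the fibers over $0$ and $\eta$ are denoted by $i\colon X_0\to X$ and $j\colon X_\eta\to X$.
\end{itemize}

\section{Trace of a bivariant class}
\label{sec1}

\subsection{}
\label{sheaves}
For a stack $X$, let $\DM(X)$ be the category of motivic sheaves with rational coefficients, with unit object $\Q$
(see \cite[\S3]{FK}, \cite[Appendix A]{Kh}).
We use its six operations, together with base change, the projection formula, localization, Poincar\'e duality for smooth morphisms, and homotopy invariance.
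The category depends only on the reduced classical truncation of $X$, and the pullback to a smooth atlas is conservative.
We put $\K_X:=a_X^!\Q$.

For morphisms $g\colon W\to X$ and $h\colon X'\to X$, let $g'\colon W'\to X'$ and $h'\colon W'\to W$ be the projections of $W':=W\times_XX'$.
We have the exchange morphism
\[
 \ex\colon h'^*g^!\to g'^!h^*.
\]
It is compatible with horizontal and vertical pasting of cartesian squares, and it is invertible when $h$ is smooth.
Moreover, for stacks $B$ and $A$ with projections $\pr\colon B\times A\to B$ and $\pr'\colon B\times A\to A$, the exchange morphism
\begin{equation}
 \label{kunneth}
 \kappa\colon\pr^*\K_B\to\pr'^!\Q
\end{equation}
is an isomorphism.
For schemes this is a K\"unneth formula of \cite[\S2]{JY}, and the general case follows by taking smooth atlases (cf.\ \cite[\S3]{FK}).

\subsection{}
\label{biv}
For $g\colon W\to X$ and $\F\in\DM(X)$, we put
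\[
 \HH(W/X,\F):=\bigoplus_{m,n}\mathrm{Hom}\bigl(\Q,g^!\F(n)[m]\bigr).
\]
We omit $\F$ when $\F=\Q$, and we write $\HH(W)$ for $\HH(W/\Spec(k))$.
By definition, $\CH_d(W)$ is the summand of $\HH(W)$ with $(m,n)=(-2d,-d)$.
These groups are covariant in $\F$, and we denote the map induced by a morphism of sheaves by the same symbol.
For $p\colon X\to Y$, we have $\HH(W/X,p^!\G)=\HH(W/Y,\G)$.

The exchange morphism gives the base change map $h^*\colon\HH(W/X,\F)\to\HH(W'/X',h^*\F)$, which is natural in $\F$ and transitive in $h$.
Suppose that $h$ is the base change of $b\colon Y'\to Y$ along $p\colon X\to Y$, and let $p'\colon X'\to Y'$ be the projection.
By pasting, for $x\in\HH(W/Y,\G)=\HH(W/X,p^!\G)$ we have
\begin{equation}
 \label{paste}
 b^*x=\ex(h^*x)\quad\text{in}\quad\HH(W'/Y',b^*\G)=\HH(W'/X',p'^!b^*\G).
\end{equation}
Composition of morphisms gives a product $\HH(V/W)\otimes\HH(W/X,\F)\to\HH(V/X,\F)$, which is natural in $\F$ and compatible with base change.

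A quasi-smooth morphism $W\to X$ has a fundamental class $[W/X]\in\HH(W/X)$, and we write $[W]$ for $[W/\Spec(k)]$.
We need the following facts from \cite[\S\S2--3]{Kh}.
\begin{enumerate}
 \item[(F1)] We have $[X/X]=1$, and $[V/W]\cdot[W/X]=[V/X]$ for quasi-smooth morphisms $V\to W\to X$.
 \item[(F2)] We have $h^*[W/X]=[W'/X']$ for any $h\colon X'\to X$.
 \item[(F3)] If $E\to W$ is a vector bundle stack, then the product with $[E/W]$ is a bijection $\HH(W)\to\HH(E)$.
\end{enumerate}

\subsection{}
\label{trace}
Let $f,g\colon C\to A$ be morphisms of stacks.
We regard $C$ as a stack over $A\times A$ by $(f,g)$, and as a stack over $A$ by $g$.
Let $Z:=C\times_{A\times A}A$ be the base change along the diagonal $\Delta$.
We call it the \emph{fixed locus} of $(f,g)$.
The trace map is the composite
\[
 \Tr_{f,g}\colon\HH(C/A)=\HH(C/A\times A,\pr'^!\Q)\xrightarrow{\kappa^{-1}}\HH(C/A\times A,\pr^*\K_A)
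 \xrightarrow{\Delta^*}\HH(Z/A,\K_A)=\HH(Z).
\]
This is the usual trace of a cohomological correspondence (\cite[\S1.2]{Va}, \cite[\S4]{FYZ1}, \cite[\S6]{FK}), written out for the constant sheaf.
Indeed, for this sheaf the evaluation morphism $\K_A\boxtimes\Q\to\Delta_*\K_A$ is the unit $\pr^*\K_A\to\Delta_*\Delta^*\pr^*\K_A$.
In the situation of the Introduction, $\Sht(C)$ is the fixed locus of $(\Fr\circ c_0,c_1)$, and
\begin{equation}
 \label{trsht}
 \Tr^{\Sht}(\mathfrak{c}_A)=\Tr_{\Fr\circ c_0,\,c_1}\bigl([C/A]\bigr).
\end{equation}

\begin{lem*}
 Let $\theta\in\HH(C/A)$.
 \begin{enumerate}
  \item Let $C\xrightarrow{e}B\xrightarrow{h}A$ be a factorization of $f$.
        Regard $C$ as a stack over $B\times A$ by $(e,g)$, and put $\gamma:=(\id,h)\colon B\to B\times A$.
        Then $Z$ is the base change of $C$ along $\gamma$, and $\Tr_{f,g}(\theta)$ is the image of $\theta$ under
        \[
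         \HH(C/A)\xrightarrow{\kappa^{-1}}\HH(C/B\times A,\pr^*\K_B)\xrightarrow{\gamma^*}\HH(Z/B,\K_B)=\HH(Z).
        \]
  \item Let $\pi\colon E\to C$ be a morphism and $x\in\HH(E/C)$.
        Put $E_Z:=E\times_CZ$, and let $x_Z\in\HH(E_Z/Z)$ be the base change of $x$.
        Then $E_Z$ is the fixed locus of $(f\pi,g\pi)$, and $\Tr_{f\pi,g\pi}(x\cdot\theta)=x_Z\cdot\Tr_{f,g}(\theta)$.
 \end{enumerate}
\end{lem*}
\begin{proof}
 Both squares of the diagram
 \[
  \xymatrix@C=45pt{
   B\ar[r]^-{\gamma}\ar[d]_h&B\times A\ar[r]^-{\pr}\ar[d]^{h\times\id}&B\ar[d]^h\\
   A\ar[r]^-{\Delta}&A\times A\ar[r]^-{\pr}&A}
 \]
 are cartesian, and the left one gives the description of $Z$.
 Let $\ex_{\mathrm{l}}$ and $\ex_{\mathrm{r}}$ be their exchange morphisms,
 and let $\kappa_B$ and $\kappa_A$ be the isomorphisms (\ref{kunneth}) on $B\times A$ and $A\times A$.
 By vertical pasting, $\kappa_B=(h\times\id)^!(\kappa_A)\circ\ex_{\mathrm{r}}$.
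 Thus, putting $\theta':=\kappa_B^{-1}\theta$, we have $\kappa_A^{-1}\theta=\ex_{\mathrm{r}}(\theta')$.
 By (\ref{paste}),
 \[
  \Tr_{f,g}(\theta)=\Delta^*\bigl(\ex_{\mathrm{r}}(\theta')\bigr)=(\ex_{\mathrm{l}}\circ\gamma^*\ex_{\mathrm{r}})(\gamma^*\theta').
 \]
 The two horizontal composites in the diagram are identities, so $\ex_{\mathrm{l}}\circ\gamma^*\ex_{\mathrm{r}}=\id$ by horizontal pasting.
 This proves the first assertion.
 The second holds because the product commutes with $\kappa^{-1}$ and with base change.
\end{proof}

\subsection{}
\label{null}
We say that a morphism $h\colon B\to A$ \emph{has zero differential} if the morphism of cotangent complexes
$\mathrm{d}h\colon h^*\LL_A\to\LL_B$ is null-homotopic.
In this case $h\circ e$ has zero differential for any $e\colon C\to B$.
The next lemma is essentially \cite[Lem 4.2.1]{FYZ1}.

\begin{lem*}
 \begin{enumerate}
  \item If $k=\Fq$, the Frobenius endomorphism of any stack has zero differential.
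  \item Let $f,g\colon C\to A$ be morphisms of lafp stacks.
        If $f$ has zero differential and $g$ is quasi-smooth of relative dimension $d$,
        then the fixed locus $Z$ is quasi-smooth of dimension $d$ over $k$.
 \end{enumerate}
\end{lem*}
\begin{proof}
 On a trivial square-zero extension $R\oplus M$ of a simplicial $\Fq$-algebra, Frobenius is given levelwise by $(x,m)\mapsto(x^q,0)$.
 Hence it factors through the projection to $R$, functorially in $(R,M)$.
 The first assertion follows by the universal property of the cotangent complex.
 For the second, $\LL_Z$ is the cofiber of $\mathrm{d}g-\mathrm{d}f\colon\LL_A|_Z\to\LL_C|_Z$, and is therefore isomorphic to $\LL_{C/A}|_Z$.
 Since $Z$ is lafp, it is quasi-smooth of dimension $d$.
\end{proof}

\section{Local acyclicity of normal deformation}
\label{sec2}

\subsection{}
\label{deform}
For a stack $X$, the \emph{normal deformation} $D_X$ is the functor on derived $S$-schemes given by
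\[
 D_X(T):=X(T_0),\qquad T_0=T\times_S\{0\}.
\]
Restriction from $T$ to $T_0$ defines a morphism $z\colon X\times S\to D_X$.
For a morphism $X\to Y$, we put $D_{X/Y}:=D_X\times_{D_Y}(Y\times S)$.
The morphism $z$ lifts to $X\times S\to D_{X/Y}$, which we also denote by $z$.

By \cite[Thm A]{HKR}, $D_{X/Y}$ is a derived Artin stack.
Its fiber over $\eta$ is $Y\times\eta$, and its fiber over $0$ is the normal bundle $N_{X/Y}=\mathbf{V}_X(\LL_{X/Y}[-1])$.
Over $0$, the morphism $z$ is the zero section, and $N_{X/Y}\to Y$ factors through the projection to $X$.
If $X\to Y$ is quasi-smooth, then $N_{X/Y}\to X$ is a vector bundle stack.

In particular, $D_X=D_{X/\Spec(k)}$ is a derived Artin stack with $(D_X)_\eta=\eta$.
We denote its fiber over $0$ by $N_X$, and the projection by $\pi_X\colon N_X\to X$.
We have $N_X(R)=X(R\oplus R[1])$, so the morphism $N_B\to N_A$ induced by $h\colon B\to A$ is the one defined by $\mathrm{d}h$.
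Finally, the definition shows that the functor $X\mapsto D_X$, with values in derived stacks over $S$, commutes with finite limits.

\subsection{}
\label{chart}
We need charts for $D_A$.
For a $k$-scheme $Y$ and a morphism $\varphi\colon Y\to\A^n$, consider the classical scheme
\[
 W_\varphi:=\bigl\{(y,u,t)\in Y\times\A^n\times S\bigm|\varphi(y)=tu\bigr\}.
\]

\begin{lem*}
 \begin{enumerate}
  \item If a morphism of stacks $X\to Y$ is smooth {\normalfont(}resp.\ quasi-smooth{\normalfont)}, then so is $D_X\to D_Y$.
  \item Let $A$ be an lafp stack, and let $U\to A$ be a smooth morphism with $U$ affine.
        Choose a closed immersion $U\to Y:=\A^m$ which is not surjective.
        Then $D_{U/Y}\to D_A$ is smooth, and these morphisms cover $D_A$ as $U$ varies.
  \item In the situation of 2, there exists a nonzero $\varphi\colon Y\to\A^n$ such that
        the classical truncation of $D_{U/Y}$ is a closed subscheme of $W_\varphi$ containing $(W_\varphi)_\eta$,
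        and $z$ maps $U\times S$ into the locus $\{u=0\}$.
 \end{enumerate}
 In particular, if $A$ is lafp, then $D_A$ is a stack in the sense of our conventions.
\end{lem*}
\begin{proof}
 The functor $T\mapsto T_0$ commutes with cofiltered limits of affine schemes, so $D_X\to D_Y$ is locally of finite presentation.
 Evaluating on trivial square-zero extensions, we see that its tangent complex at a point $T\to D_X$ is $i_*(\mathbb{T}_{X/Y}|_{T_0})$.
 The complex $i_*\mathcal{O}_{T_0}$ is perfect of Tor-amplitude $[-1,0]$, in cohomological degrees.
 Hence $i_*$ preserves perfect complexes of Tor-amplitude $\leq0$ (resp.\ $\leq1$), and 1 follows.

 For a derived $k[t]$-algebra $T$, we write $T/t:=T\otimes^{\mathbb{L}}_{k[t]}k$.
 On points, the morphism $Y\times S\to D_Y$ is the map $T^m\to(T/t)^m$, so it is a torsor under $\mathbb{G}_{\mathrm{a}}^m$.
 Its base change $D_{U/Y}\to D_U$ is therefore smooth and surjective, and $D_U\to D_A$ is smooth by 1.
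 A geometric point of $N_A$ is a morphism $\Spec(L\oplus L[1])\to A$ with $L$ an algebraically closed field.
 By smoothness, it lifts to $U$ as soon as the underlying $L$-point does.
 This proves 2.

 Let us prove 3.
 Write $U=\Spec(R)$, and let $I$ be the fiber of $\mathcal{O}(Y)\to R$.
 Since $\pi_1R$ is a finite module, $\pi_0I$ has finitely many generators.
 Their images in $\mathcal{O}(Y)$ define $\varphi\colon Y\to\A^n$, which is nonzero because $U\to Y$ is not surjective.
 The generators also define a $Y$-morphism from $U$ to the derived zero locus $U'=\Spec(R')$ of $\varphi$.
 By construction, $R'\to R$ is bijective on $\pi_0$ and surjective on $\pi_1$.
 The fiber of $T^n\to(T/t)^n$ is $T^n$, mapping by multiplication by $t$.
 Hence the classical truncation of $D_{U'/Y}$ is $W_\varphi$, and $z$ is given by $u=0$.

 Now, $R$ is obtained from $R'$ by attaching cells of dimension $\geq2$.
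 Let $x_\nu\in\pi_1R'$ be the classes along which the $2$-cells are attached.
 If $T$ is discrete, then $\pi_1(T/t)=\mathrm{Ker}(t\colon T\to T)$ and $\pi_l(T/t)=0$ for $l\geq2$.
 Thus a morphism $R'\to T/t$ extends to $R$ if and only if all the $x_\nu$ map to zero in $\pi_1(T/t)\subset T$,
 and in this case the space of extensions is contractible.
 The images of the $x_\nu$ are functorial in $T$, so they are regular functions on $W_\varphi$ killed by $t$.
 The classical truncation of $D_{U/Y}$ is their common zero locus.
\end{proof}

\subsection{}
\label{contract}
The next lemma is the contraction principle, and its proof follows the argument of Springer \cite{Sp} (see also \cite{Br}).
We write it out to make clear that it applies to motivic sheaves.

\begin{lem*}
 Let $p\colon W\to X$ be a separated morphism of $k$-schemes of finite type, with a section $s$.
 Let $\mu\colon\A^1\times W\to W$ be an action of the multiplicative monoid $\A^1$ over $X$ such that $\mu(0,-)=s\circ p$.
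 Let $\G\in\DM(W)$, and assume that $\mu^*\G$ and $\pr_W^*\G$ are isomorphic on $\Gm\times W$.
 Then $p_*\G\to p_*s_*s^*\G=s^*\G$ is an isomorphism.
\end{lem*}
\begin{proof}
 The section $s$ is fixed by the action, so the fiber of $\G\to s_*s^*\G$ satisfies the same assumption as $\G$.
 We may therefore assume that $s^*\G=0$, and we have to show that $p_*\G=0$.
 Now $\mu^*\G$ vanishes on $\{0\}\times W$, so the given isomorphism extends to a morphism $\nu\colon\mu^*\G\to\pr_W^*\G$.
 Put $\tilde{p}:=\id_{\A^1}\times p$ and $\tau(\lambda,w):=(\lambda,\mu(\lambda,w))$.
 Since $\tilde{p}\circ\tau=\tilde{p}$, we get an endomorphism
 \[
  \tilde{p}_*\pr_W^*\G\to\tilde{p}_*\tau_*\tau^*\pr_W^*\G=\tilde{p}_*\mu^*\G\xrightarrow{\ \nu\ }\tilde{p}_*\pr_W^*\G.
 \]
 It is invertible over $\Gm\times X$.
 By smooth base change, $\tilde{p}_*\pr_W^*\G\cong\pr_X^*p_*\G$.
 In particular, the base change morphism $(\tilde{p}_*-)|_{\lambda=0}\to p_*(-|_{\lambda=0})$ is invertible on $\pr_W^*\G$.
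 As $\mu^*\G|_{\lambda=0}=0$, it follows that our endomorphism is zero at $\lambda=0$.
 On the other hand, $\pr_X^*$ is fully faithful by homotopy invariance, so the restrictions to $\lambda=0$ and $\lambda=1$ coincide.
 Thus the zero endomorphism of $p_*\G$ is invertible.
\end{proof}

\subsection{}
\label{acyc}
We can now prove that $D_A\to S$ is locally acyclic along $z$, in the form which is needed in \S\ref{sec3}.

\begin{thm*}
 Let $A$ be an lafp stack, $X$ be a stack over $S$, and $\F\in\DM(X_\eta)$.
 Let $p\colon X\times_SD_A\to X$ be the projection.
 Then the base change morphism
 \[
  \beta\colon p^*j_*\F\to j_*p_\eta^*\F
 \]
 becomes an isomorphism after pulling back by $\id\times z\colon X\times A=X\times_S(A\times S)\to X\times_SD_A$.
\end{thm*}

For $X=S$ and $\F=\Q$, this is an analogue of Verdier's theorem on the restriction of a specialization to the zero section \cite{Ve}.
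The passage to arbitrary $X$ plays the role of the K\"unneth formula for nearby cycles.
As in Varshavsky's treatment of Verdier's theorem \cite[\S3]{Va}, we use an alteration.
It makes the equations of $A$ monomial, and the chart then acquires a contracting action over $X$.

\begin{proof}
 The formation of $\beta$ commutes with smooth pullback.
 Hence we may assume that $X$ is a classical affine scheme, and we may replace $A\times S\to D_A$ by $U\times S\to D_{U/Y}$ as in Lemma \ref{chart}.
 The formation of $\beta$ also commutes with the restriction to a closed subscheme containing the fiber over $\eta$.
 By Lemma \ref{chart}.3, we may thus replace $X\times_SD_{U/Y}$ by the classical scheme
 \[
  W:=\bigl\{(x,y,u)\in X\times Y\times\A^n\bigm|\varphi(y)=t(x)u\bigr\}.
 \]
 We still write $p\colon W\to X$ for the projection.
 Put $\M:=j_*\F$, so that $i^!\M=0$.
 The morphism $\beta$ is the unit $p^*\M\to j_*j^*p^*\M$, and its fiber is
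 \[
  \G_Y:=i_*i^!p^*\M.
 \]
 We must show that $\G_Y$ vanishes on $\{u=0\}=X\times\varphi^{-1}(0)$.

 Blow up the nonzero ideal of $Y$ generated by the components of $\varphi$, and apply \cite[Thm 4.1]{dJ}.
 Since $k$ is perfect, we obtain a proper, surjective, generically \'etale morphism $v\colon Y'\to Y$ with $Y'$ smooth and connected,
 such that $(\varphi v)^{-1}(0)$ is a Cartier divisor whose support has strict normal crossings.
 The composite $\Q\to v_*\Q\cong v_!v^!\Q\to\Q$ is an element of $\mathrm{End}_{\DM(Y)}(\Q)=\Q$.
 It equals $\deg(v)$, as one sees over an open subset where $v$ is finite \'etale.
 Hence $\Q$ is a direct summand of $v_*\Q$.
 Let $v_W$ be the base change of $v$ to $W$.
 By proper base change and the projection formula, $p^*\M$ is a direct summand of $v_{W*}v_W^*p^*\M$.
 Since $i_*i^!$ commutes with $v_{W*}$, the object $\G_Y$ is a direct summand of $v_{W*}\G_{Y'}$, where $\G_{Y'}$ is defined by means of $\varphi v$.
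 By proper base change again, it suffices to prove the vanishing for $(Y',\varphi v)$.
 We now write $(Y,\varphi)$ for this pair.

 For $r\geq1$, let $Y_r$ be the locally closed set of the points which lie on exactly $r$ components of $\varphi^{-1}(0)$.
 By localization, it suffices to show that $\G_Y$ vanishes on each $X\times Y_r\times\{0\}$, and this is a local question on $Y$.
 Near a closed point of $Y_r$, there are \'etale coordinates $y_1,\dots,y_m$ such that $Y_r=\{y_1=\dots=y_r=0\}$ and
 \[
  \varphi=y_1^{b_1}\cdots y_r^{b_r}\cdot w,\qquad b_1,\dots,b_r>0,
 \]
 where $w\colon Y\to\A^n$ vanishes nowhere.
 After shrinking $Y$, the vector $w$ is the first column of an invertible matrix.
 By the corresponding linear change of $u$, we may assume that $w=(1,0,\dots,0)$.
 The formation of $\G_Y$ commutes with \'etale pullback, so we may assume that $Y=\A^m$.
 We absorb the coordinates $y_{r+1},\dots,y_m$ into $X$, which preserves the condition $i^!\M=0$ by smooth base change.
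 We are left with
 \[
  W=\bigl\{y_1^{b_1}\cdots y_r^{b_r}=tu_1,\quad tu_2=\dots=tu_n=0\bigr\}\subset X\times\A^r\times\A^n,
 \]
 and we must show that $s^*\G_Y=0$, where $s\colon X\to W$ is the section $y=u=0$.

 The monoid $\A^1$ acts on $W$ over $X$ by $\lambda\cdot(y,u)=(\lambda y,\lambda^{b_1+\dots+b_r}u)$, and $0$ acts by $s\circ p$.
 The action and the projection $\Gm\times W\to W$ are smooth morphisms over $X$.
 Hence both $p^*\M$ and $\G_Y$ satisfy the assumption of Lemma \ref{contract}.
 Applying the lemma twice, we get
 \[
  s^*\G_Y\cong p_*i_*i^!p^*\M\cong i_*i^!p_*p^*\M\cong i_*i^!\M=0.\qedhere
 \]
\end{proof}

\section{Computation of the trace}
\label{sec3}

\subsection{}
\label{generic}
For a stack $X$ over $S$, we put $\J_X:=j_*\Q$.
It receives the unit $\Q\to\J_X$.
By adjunction, a morphism with target $\J_X$ is determined by its restriction to $X_\eta$.
For an $S$-morphism $h\colon X'\to X$, we have $h^!\J_X\cong j_*h_\eta^!\Q$ by base change, so that restriction gives an isomorphism
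\begin{equation}
 \label{res}
 \HH(X'/X,\J_X)\xrightarrow{\ \sim\ }\HH(X'_\eta/X_\eta).
\end{equation}
If $h_\eta$ is an isomorphism, we identify $h^!\J_X$ with $\J_{X'}$.
We denote by $\beta_h\colon h^*\J_X\to\J_{X'}$ the unique morphism which is the identity over $\eta$.
It is compatible with the units.

By Lemma \ref{contract} applied to $S\to\Spec(k)$, we have $i^*\J_S\cong a_{\eta*}\Q$.
Evaluation at $1\in\eta$ therefore gives a retraction
\[
 \rho_0\colon i^*\J_S\to\Q
\]
of the unit $\Q\to i^*\J_S$.

\subsection{}
\label{general}
The following theorem contains the Trace Conjecture.

\begin{thm*}
 Let $f,g\colon C\to A$ be morphisms of lafp stacks, with fixed locus $Z$.
 Assume that $f$ has zero differential and that $g$ is quasi-smooth of relative dimension $d$.
 Then
 \[
  \Tr_{f,g}\bigl([C/A]\bigr)=[Z]\quad\text{in}\quad\CH_d(Z).
 \]
\end{thm*}

\begin{proof}
 The class $[Z]$ is defined by Lemma \ref{null}.
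 Let $\pi\colon E:=N_{C/A}\to C$ be the normal bundle of $g$, which is a vector bundle stack.
 By (F1), (F2) and Lemma \ref{trace}.2, we have
 \[
  \Tr_{f\pi,g\pi}\bigl([E/A]\bigr)=[E_Z/Z]\cdot\Tr_{f,g}\bigl([C/A]\bigr),\qquad[E_Z]=[E_Z/Z]\cdot[Z].
 \]
 By (F3), it suffices to show that
 \begin{equation}
  \label{goal}
  \Tr_{f\pi,g\pi}\bigl([E/A]\bigr)=[E_Z].
 \end{equation}

 We first set up the family.
 Choose a factorization $C\xrightarrow{e}B\xrightarrow{h}A$ of $f$ such that $B$ is lafp and $h$ has zero differential.
 One can always take $B=C$ and $h=f$; the letter $B$ only serves to distinguish the two roles of $C$.
 Put $P:=D_B\times_SD_A$, and denote the projections and the structural morphisms by
 \[
  p\colon P\to D_B,\qquad p'\colon P\to D_A,\qquad s_B\colon D_B\to S,\qquad s_A\colon D_A\to S.
 \]
 The pair $(e,g)$ induces $D_C\to P$, and the pair $(\id,h)$ induces a section $\gamma\colon D_B\to P$ of $p$.
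 Since normal deformation commutes with finite limits, the base change of $D_C\to P$ along $\gamma$ is $D_Z$.
 All these stacks have fiber $\eta$ over $\eta$.
 By (\ref{res}), there is a unique class
 \[
  \varepsilon\in\HH(D_C/P,\J_P)=\HH(D_C/D_A,\J_{D_A})
 \]
 whose restriction over $\eta$ is $1$.
 The morphisms $D_C\to D_A$ and $D_Z\to S$ are quasi-smooth by Lemma \ref{chart}, and their fundamental classes also restrict to $1$ over $\eta$.
 Thus (\ref{res}) gives the following:
 \begin{enumerate}
  \item[(a)] the class $\varepsilon$ is the image of $[D_C/D_A]$ under the unit $\Q\to\J_{D_A}$;
  \item[(b)] the class $\beta_\gamma(\gamma^*\varepsilon)\in\HH(D_Z/D_B,\J_{D_B})=\HH(D_Z/S,\J_S)$ is the image of $[D_Z/S]$ under the unit $\Q\to\J_S$.
 \end{enumerate}

 Next, we pass to $t=0$.
 Let $o\colon A\to N_A\to D_A$ be the zero section, and let
 \[
  \sigma\colon N_B\times A\to P
 \]
 be the base change of $o$ along $p'$.
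 As before, $\pr$ and $\pr'$ denote the projections of $N_B\times A$.
 The base change of $D_C\to P$ along $\sigma$ is $D_C\times_{D_A}A=E$.
 Its morphism to $N_B\times A$ is $(e',g\pi)$, where $e'$ is the composite $E\to N_C\to N_B$.
 Since $\pi_Be'\simeq e\pi$, we have the factorization
 \begin{equation}
  \label{factor}
  f\pi\colon E\xrightarrow{\ e'\ }N_B\xrightarrow{\ h\pi_B\ }A.
 \end{equation}
 Put $\gamma_0:=(\id,h\pi_B)\colon N_B\to N_B\times A$.
 Because $h$ has zero differential, the morphism $N_B\to N_A$ induced by $h$ is homotopic to the composite of $h\pi_B$ and the zero section.
 We fix such a homotopy.
 It amounts to a homotopy
 \begin{equation}
  \label{homotopy}
  \sigma\circ\gamma_0\simeq\gamma\circ i\colon N_B\to P
 \end{equation}
 of morphisms over $D_B$.
 The base change of $D_C\to P$ along the left hand side is $E_Z$, by Lemma \ref{trace} and (\ref{factor}).
 The base change along the right hand side is $N_Z$.
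 We identify these two derived stacks by (\ref{homotopy}).
 In particular, $[E_Z]=[N_Z]$.

 Put $\Psi:=i^*\J_{D_B}\in\DM(N_B)$.
 The morphism $\sigma$ factors through $\id\times z\colon D_B\times A\to P$.
 Hence Theorem \ref{acyc}, applied to $X=D_B$, shows that
 \[
  \sigma^*\beta_p\colon\pr^*\Psi=\sigma^*p^*\J_{D_B}\to\sigma^*\J_P
 \]
 is an isomorphism.
 This allows us to define
 \[
  \alpha:=(\sigma^*\beta_p)^{-1}(\sigma^*\varepsilon)\in\HH(E/N_B\times A,\pr^*\Psi).
 \]
 We also define
 \[
  \rho\colon\Psi=i^*s_B^!\J_S\xrightarrow{\ \ex\ }a_{N_B}^!i^*\J_S\xrightarrow{\ \rho_0\ }a_{N_B}^!\Q=\K_{N_B},
 \]
 and we write $\rho(\alpha)\in\HH(E/N_B\times A,\pr^*\K_{N_B})$ for the image of $\alpha$ under $\pr^*\rho$.

 \begin{cl}
  We have
  \begin{enumerate}
   \item $\gamma_0^*\bigl(\rho(\alpha)\bigr)=[N_Z]$ in $\HH(N_Z/N_B,\K_{N_B})=\HH(N_Z)$;
   \item $\kappa\bigl(\rho(\alpha)\bigr)=[E/A]$ in $\HH(E/N_B\times A,\pr'^!\Q)=\HH(E/A)$.
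  \end{enumerate}
 \end{cl}

 \noindent
 The claim implies (\ref{goal}), since Lemma \ref{trace}.1 for the factorization (\ref{factor}) then gives
 \[
  \Tr_{f\pi,g\pi}\bigl([E/A]\bigr)=\gamma_0^*\kappa^{-1}[E/A]=\gamma_0^*\bigl(\rho(\alpha)\bigr)=[N_Z]=[E_Z].
 \]

 We prove the first equality of the claim.
 The homotopy (\ref{homotopy}) identifies the isomorphism $\gamma_0^*\sigma^*\beta_p$ with $i^*\gamma^*\beta_p\colon\Psi\to i^*\gamma^*\J_P$.
 The endomorphism $\beta_\gamma\circ\gamma^*\beta_p$ of $\J_{D_B}$ is the identity, because it is so over $\eta$.
 Hence the inverse of $i^*\gamma^*\beta_p$ is $i^*\beta_\gamma$.
 By the transitivity of base change, we obtain
 \[
  \gamma_0^*\alpha=i^*\bigl(\beta_\gamma(\gamma^*\varepsilon)\bigr)\quad\text{in}\quad\HH(N_Z/N_B,\Psi).
 \]
 By (b), (\ref{paste}) and (F2), the class $\ex(\gamma_0^*\alpha)\in\HH(N_Z/\Spec(k),i^*\J_S)$ is the image of $[N_Z]$ under the unit $\Q\to i^*\J_S$.
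 Applying the retraction $\rho_0$, we get the first equality.

 For the second equality, note that $\J_{D_B}=s_B^!\J_S$ and $\J_P=p'^!\J_{D_A}$, and that $o^*s_A^*\J_S=a_A^*i^*\J_S$.
 Consider the following diagram in $\DM(N_B\times A)$:
 \[
  \xymatrix@C=42pt{
   \sigma^*p^*s_B^!\J_S\ar[r]^-{\ex}\ar[d]_{\ex}&
   \sigma^*p'^!s_A^*\J_S\ar[r]^-{\beta_{s_A}}\ar[d]^{\ex}&
   \sigma^*p'^!\J_{D_A}\ar[d]^{\ex}\\
   \pr^*a_{N_B}^!i^*\J_S\ar[r]^-{\ex}\ar[d]_{\rho_0}&
   \pr'^!a_A^*i^*\J_S\ar[r]^-{\beta_{s_A}}_-{\sim}\ar[d]^{\rho_0}&
   \pr'^!o^*\J_{D_A}\\
   \pr^*\K_{N_B}\ar[r]^-{\kappa}&\pr'^!\Q.&}
 \]
 The upper left square commutes by pasting: both composites are the exchange morphism for the base change of $s_B$ along $A\to\{0\}\to S$.
 The other two squares commute by naturality.
 The arrow marked with $\sim$ is an isomorphism by Theorem \ref{acyc} applied to $X=S$.
 The composite of the left column is $\pr^*\rho$.
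 The composite of the top row is $\sigma^*\beta_p$, because the morphisms $\beta_p$ and $p'^!(\beta_{s_A})\circ\ex$ from $p^*\J_{D_B}$ to $\J_P$ agree over $\eta$.

 We apply $\HH(E/N_B\times A,-)$ to the diagram, and follow the class $\alpha$ from the upper left corner.
 Its image in the upper right corner is $\sigma^*\varepsilon$.
 By (\ref{paste}), its image in $\HH(E/A,o^*\J_{D_A})$ is $o^*\varepsilon$.
 By (a) and (F2), this is the image of $[E/A]$ under the unit $\Q\to o^*\J_{D_A}$.
 The marked arrow is an isomorphism compatible with the units.
 Therefore the image of $\alpha$ in $\HH(E/A,a_A^*i^*\J_S)$ is the image of $[E/A]$ under the unit $\Q\to a_A^*i^*\J_S$.
 Applying $\rho_0$, we get $\kappa(\rho(\alpha))=[E/A]$, as claimed.
\end{proof}

\subsection{Proof of the Trace Conjecture}\mbox{}\\
Let $k=\Fq$, and let $A$ and $C$ be as in the Introduction.
The stack $C$ is lafp, being quasi-smooth over $A$.
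By Lemma \ref{null}.1, the morphism $\Fr\circ c_0$ has zero differential.
In view of (\ref{trsht}), the conjecture is Theorem \ref{general} for $(f,g)=(\Fr\circ c_0,c_1)$.
\qed

\section{Concluding remarks}

\subsection{}
\label{ladic}
The proof uses only the formal properties listed in \ref{sheaves} and \ref{biv}, and the invertibility of the degree of the alteration in \ref{acyc}.
Let $\ell$ be a prime invertible in $k$.
With the six operations of \cite{LiZ}, the same proof gives Theorem \ref{general} in Borel--Moore homology with coefficients in $\Q_\ell$,
which is the setting of \cite{FYZ1}.

\subsection{}
In the proper case, we obtain a Grothendieck--Lefschetz formula for virtual classes.
Let $A$ and $C$ be as in the Introduction, and assume that they are derived schemes whose classical truncations are proper over $\Fq$.
A bar denotes the base change to an algebraic closure.
For $\xi\in\HH^{2d}(\overline{C},\Q_\ell(d))$, we define an endomorphism of $\HH^*(\overline{A},\Q_\ell)$ by
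\[
 T_\xi(x):=c_{1!}(\xi\cup c_0^*x),
\]
where $c_{1!}$ is the Gysin map given by $[C/A]$.
Let $\Sht_n(C)$ be the fixed locus of $(\Fr^n\circ c_0,c_1)$.

\begin{cor*}
 For every $n\geq1$, we have
 \[
  \int_{[\Sht_n(C)]}\xi=\sum_m(-1)^m\,\Tr\bigl(T_\xi\circ(\Fr^n)^*;\HH^m(\overline{A},\Q_\ell)\bigr).
 \]
 In particular, the generating series of these virtual intersection numbers is a rational function.
\end{cor*}
\begin{proof}
 By the Lefschetz--Verdier formula [SGA 5, Exp.\ III, \S4], the right hand side is the degree of
 $\Tr_{\Fr^n\circ c_0,\,c_1}\bigl(\xi\cdot[\overline{C}/\overline{A}]\bigr)$.
 By Lemma \ref{trace}.2 and \ref{ladic}, this class is the product of $\xi$ and the virtual class of $\overline{\Sht_n(C)}$.
\end{proof}

For $C=A$ and $\xi=1$, this is the usual formula for $\#A(\mathbb{F}_{q^n})$.
The corollary also applies to the derived fibers of a proper morphism of derived schemes equipped with a fiberwise correspondence of this kind.
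Such fibers are often singular even when the total space is smooth.

\subsection{}
Theorem \ref{general} needs some assumption on $f$ already to be stated.
If $A$ is a singular hypersurface and $f=g=\id$, then $Z$ is the derived loop space of $A$, which is not quasi-smooth.
It would be interesting to know whether the formula holds whenever both $g$ and $Z$ are quasi-smooth.
Our proof does not give this, since the homotopy (\ref{homotopy}) uses the vanishing of the differential.

\end{document}
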